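\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\length}{length}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title[Local rings of finite global dimension]
{Zero divisors and noetherian local rings of finite global dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a noetherian local ring of finite global dimension, not
necessarily commutative, whose radical $J$ has the Artin--Rees property.
For example, $R$ may be complete. We prove that if the first nonzero
module $\Ext^i_R(R/J,R)$ has finite length, then $R$ is a matrix ring
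over a domain, and is a maximal order. We assume no base field, grading,
polynomial identity or Auslander condition. Semilocal rings with the
corresponding properties are shown to be products of prime rings.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a left and right noetherian ring with Jacobson radical $J$.
We call $R$ semilocal if $R/J$ is artinian, and local if $R/J$ is simple
artinian. A commutative noetherian local ring of finite global dimension
is an integrally closed domain. An old problem, going back to Walker
\cite{W} and Ramras \cite{Ra}, asks whether a noncommutative one must be
prime, and hence a domain when $R/J$ is a division ring.

The Grothendieck group of such a ring is infinite cyclic. It follows that
there is only one minimal prime ideal \cite{W,BHM}, so the problem is to
exclude nilpotent ideals. When $R/J$ is a division ring this was done in
global dimension two by Ramras \cite{Ra} and in global dimension three by
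Snider \cite{Sn}. In arbitrary dimension the answer is positive for rings
with a polynomial identity \cite{SZ}, and more generally for fully
bounded rings \cite{T}. In these two cases the ring satisfies the
Auslander condition, which bounds the grade of every submodule of
$\Ext^i_R(M,R)$ for every finitely generated $M$. This condition is also
the hypothesis in the theorem of Levasseur \cite{Lev} on domains and,
together with the Macaulay condition, in the theorem of Stafford
\cite{St} on maximal orders. It is hard to verify for rings with few
normal elements. Artin, Tate and Van den Bergh \cite{ATV} were able to do
without it for noetherian regular graded algebras of dimension at most
four.

We solve the problem in all dimensions under two additional hypotheses.
The first is that $J$ has the Artin--Rees property on one side. This is
automatic when $R$ is complete. The second concerns a single module:
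\begin{itemize}
\item[(F)] if $e$ is the smallest integer with $\Ext^e_R(R/J,R)\neq0$,
then this right $R$-module has finite length.
\end{itemize}
This is a small part of the condition $\chi$ of Artin and Zhang
\cite{AZ}. If $J$ has the Artin--Rees property on both sides, we also
show that $R$ is a maximal order. We are not able to remove either
hypothesis, so the problem is not settled here for arbitrary noetherian
local rings.

The main step is to show that the derived tensor product of an ideal with
the injective hull of $R/J$ satisfies Baer's criterion for injectivity.
This rests on comparing the finite length modules on the two sides of a
bimodule. A comparison of the same kind underlies the construction of
dualizing complexes by Van den Bergh \cite{V} and by Wu and Zhang
\cite{WZ}, but we shall not need their results.

Section \ref{sec1} contains the background material. In section
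\ref{sec2} we show that (F) implies a Gorenstein condition. The result on
tensor products is proved in section \ref{sec3}. In section \ref{sec4} we
show that its conclusion forces a ring to be a product of prime rings,
and in section \ref{sec5} we combine it with the Grothendieck group to
obtain maximal orders. The main results are stated in section \ref{sec6},
and section \ref{sec7} contains examples and comments.

\section{Background}
\label{sec1}

Throughout, $R$ is a left and right noetherian ring. Modules are left
modules unless we say otherwise, and right modules are viewed as modules
over $R^{\op}$. The left and right global dimensions of $R$ agree. We
write $D(R)$ for the derived category of all left modules. Complexes are
graded cohomologically, and $G_n$ stands for $G^{-n}$.

\subsection{The Artin--Rees property}
Let $R$ be semilocal. We call a module \emph{torsion} if it is the union
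of its submodules of finite length. The radical has the \emph{left
Artin--Rees property} if for each left ideal $L$ there is an $n$ with
$L\cap J^n\subset JL$. Equivalently, every finitely generated essential
extension of a semisimple module is killed by a power of $J$
\cite[4.2.2]{MR}. Since a torsion module has essential socle, this says
that injective hulls of torsion modules are torsion.

We include a proof of the following standard fact.

\begin{lemma}
\label{complete}
If $R$ is semilocal and $J$-adically complete, then $J$ has the left and
right Artin--Rees properties.
\end{lemma}

\begin{proof}
Let $R^a\to R^b\to M\to0$ be exact. Reduce modulo $J^n$ and pass to the
limit. Inverse limits are exact on systems of modules of finite length,
so $M\cong\varprojlim M/J^nM$. In particular $\bigcap_nJ^nM=0$. If $V$ is
an essential semisimple submodule of $M$, then $V$ has finite length, so
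$V\cap J^nM=0$ for some $n$. Hence $J^nM=0$. The other side is treated in
the same way.
\end{proof}

We use the Artin--Rees property mainly through the next lemma.

\begin{lemma}
\label{test}
Assume that $R$ is semilocal and that $J$ has the left Artin--Rees
property. Let $Y$ be a bounded complex with torsion cohomology, and let
$i\in\Z$. If $\Hom_{D(R)}(V,Y[i])=0$ for all modules $V$ of finite
length, then $\Hom_{D(R)}(N,Y[i])=0$ for all finitely generated modules
$N$.
\end{lemma}

\begin{proof}
The torsion modules form a Serre subcategory which is closed under
injective hulls. Hence $Y$ is quasi-isomorphic to a bounded below complex
$I$ of torsion injective modules \cite[I.4]{H}. A morphism $N\to Y[i]$ is
represented by a homomorphism from $N$ to the cocycles in $I^i$. Its
image $V$ is finitely generated and torsion, so it has finite length. The
morphism factors through $V$ and is therefore zero.
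\end{proof}

\subsection{Noetherian bimodules}
An $R$-bimodule is called \emph{noetherian} if it is finitely generated
on each side. Ideals and factor rings of $R$ are examples. By a theorem
of Lenagan \cite{Len}, \cite[4.1.6]{MR}, a bimodule which is noetherian
on one side and of finite length on the other has finite length on both
sides.

\begin{lemma}
\label{bimodule}
Let $R$ be semilocal and let $B$ be a noetherian bimodule. If $V$ is a
left module of finite length, then so is $\Tor^R_i(B,V)$ for each $i$. If
$W$ is a right module of finite length, then so is $\Tor^R_i(W,B)$.
\end{lemma}

\begin{proof}
By symmetry we need only prove the first statement. Each simple module is
a summand of $R/J$, so by induction on the length we may take $V=R/J$.
Then $\Tor^R_i(B,R/J)$ is a bimodule. Resolving the left module $R/J$ by
finitely generated free modules shows that it is a subquotient of some
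$B^n$ as a left module. Resolving the right module $B$ shows that it is a
subquotient of some $(R/J)^m$ as a right module. Now apply Lenagan's
theorem.
\end{proof}

\subsection{Injective modules}
If $M$ is a finitely generated right module and $E$ is an injective left
module, then there are natural isomorphisms
\begin{equation}
\label{dual}
\Tor^R_i(M,E)\cong\Hom_R(\Ext^i_{R^{\op}}(M,R),E)
\end{equation}
by \cite[VI.5]{CE}. For $i=0$ the element $m\otimes e$ corresponds to the
map $f\mapsto f(m)e$. If $R$ is semilocal, then the injective hull of
$R/J$ is a cogenerator. Note that a cogenerator is a faithful module.

\subsection{Orders}
If $R$ is semiprime, we denote by $Q(R)$ its semisimple ring of
fractions. It is flat over $R$ on both sides. Let $R$ be prime and let
$I$ be a nonzero ideal. Then $I$ contains a regular element. Put
\[
O_l(I)=\{q\in Q(R)\mid qI\subset I\},\qquad
O_r(I)=\{q\in Q(R)\mid Iq\subset I\}.
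\]
The ring $R$ is a maximal order if and only if $O_l(I)=R=O_r(I)$ for all
nonzero ideals $I$ \cite[5.1.4]{MR}. The following reduction to prime
ideals is well known.

\begin{lemma}
\label{conductor}
Let $R$ be prime, and let $P$ be maximal among the nonzero ideals for
which $O_l(P)\neq R$. Then $P$ is a prime ideal, and
$P=\{r\in R\mid O_l(P)r\subset R\}$.
\end{lemma}

\begin{proof}
Clearly $P\ne R$. Put $T=O_l(P)$. Suppose that $AB\subset P$ for ideals
$A,B$ strictly containing $P$. We may take $A=\{r\in R\mid rB\subset P\}$.
Since $TAB\subset P\subset B$, we have $TA\subset O_l(B)=R$, and then
$TA\subset A$. Thus $T\subset O_l(A)=R$, which is a contradiction. So $P$
is prime. The ideal $C=\{r\in R\mid Tr\subset R\}$ contains $P$ and
satisfies $TC\subset C$. Hence $C=P$ by maximality.
\end{proof}

\section{The Gorenstein condition}
\label{sec2}

Let $R$ be semilocal of finite global dimension $d$. We shall need the
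following condition.
\begin{itemize}
\item[(G)] The right modules $\Ext^i_R(R/J,R)$ have finite length for all
$i$, and $\Ext^i_{R^{\op}}(R/J,R)=0$ for $i<d$.
\end{itemize}
In this section we show that for local rings (G) follows from (F). The
integer $e$ in (F) exists because $R/J$ has finite projective dimension.
The first half of the proof is the usual argument for the
Auslander--Buchsbaum formula; compare \cite{J}.

\begin{proposition}
\label{gorenstein}
Let $R$ be local of finite global dimension $d$, and assume \textup{(F)}.
Then both $R$ and $R^{\op}$ satisfy \textup{(G)}.
\end{proposition}

\begin{proof}
Put $k=R/J$ and $W=\Ext^e_R(k,R)$. We first show that $e=d$. Otherwise
there is a finitely generated module of projective dimension $n>e$. Let
$L$ be its $(n-1)$-th syzygy in a resolution by finitely generated
projectives. Then $L$ has projective dimension one. By induction on $j$,
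the functor $\Ext^i_R(k,-)$ vanishes on $j$-th syzygies for
$i<\min(j,e)$. Hence $\Ext^i_R(k,L)=0$ for $i<e$.

Since $k$ is simple artinian, we may replace $L$ by a finite direct sum
of copies of itself and assume that $L/JL$ is free over $k$. There is
then an exact sequence
\[
0\to F'\to F\to L\to0
\]
with $F$ finitely generated and free, $F'$ projective and nonzero, and
$F'\subset JF$. The map $\Ext^e_R(k,F')\to\Ext^e_R(k,F)$ is injective,
and it identifies with $W\otimes_RF'\to W\otimes_RF$. Let $W_0$ be a
simple submodule of $W$. Then $W_0\otimes_RF'=W_0\otimes_kF'/JF'$ is a
nonzero subgroup of $W\otimes_RF'$. It maps to zero in $W\otimes_RF$
because $W_0J=0$. This contradiction shows that $e=d$.

Thus $\Ext^i_R(k,R)=0$ for $i\ne d$. The dual of a resolution of $k$ of
length $d$ by finitely generated projectives is therefore a resolution of
$W$. Dualizing again, we find that $\Ext^i_{R^{\op}}(W,R)$ is $k$ for
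$i=d$ and zero otherwise.

Let $V$ be the simple right module, and let $e'$ be the smallest integer
with $\Ext^{e'}_{R^{\op}}(V,R)\neq0$. All composition factors of $W$ are
isomorphic to $V$. So a surjection $W\to V$ induces an injection
\[
\Ext^{e'}_{R^{\op}}(V,R)\to\Ext^{e'}_{R^{\op}}(W,R).
\]
Hence $e'=d$, and $\Ext^d_{R^{\op}}(V,R)$ has finite length.
\end{proof}

\section{Tensor products of bimodules with injective modules}
\label{sec3}

Let $R$ have finite global dimension. Let $E$ be an injective
cogenerator, and let $G\to E$ be a projective resolution of finite
length. For a bimodule $B$ we have a complex of left modules
$B\otimes_RG$. It lies in degrees $\le0$, and its cohomology in degree
$-i$ is $\Tor_i^R(B,E)$. We consider the following property of $E$.
\begin{itemize}
\item[(B)] $\Hom_{D(R)}(N,(B\otimes_RG)[i])=0$ for all noetherian
bimodules $B$, all finitely generated modules $N$ and all $i>0$.
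\end{itemize}
For $B=R$ this only expresses that $E$ is injective.

\begin{proposition}
\label{key}
Let $R$ be semilocal of finite global dimension $d$. Assume that $J$ has
the left Artin--Rees property and that \textup{(G)} holds. Then the
injective hull $E$ of $R/J$ has property \textup{(B)}.
\end{proposition}

\begin{proof}
The module $E$ is torsion. Since $\Tor$ commutes with direct limits,
Lemma \ref{bimodule} shows that $B\otimes_RG$ has torsion cohomology. By
Lemma \ref{test} we may therefore assume that $N$ has finite length.

Let $F\to N$ be a resolution of length at most $d$ by finitely generated
projectives. Put $F^*=\Hom_R(F,R)$ and $X=F^*\otimes_RB$. These are
complexes of right modules in degrees $0,\ldots,d$, and
\[
\Hom_{D(R)}(N,(B\otimes_RG)[i])
=H^i(\Hom_R(F,B\otimes_RG))=H^i(X\otimes_RG).
\]
By the first part of (G), the modules $H^q(F^*)=\Ext^q_R(N,R)$ have
finite length. As $F^*$ consists of projectives, there is a spectral
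sequence of right modules
\[
\Tor^R_p(H^q(F^*),B)\Rightarrow H^{q-p}(X).
\]
So by Lemma \ref{bimodule} each $H^q(X)$ has finite length.

The second part of (G) now gives $\Ext^p_{R^{\op}}(H^q(X),R)=0$ for
$p<d$. By \eqref{dual} we get $\Tor^R_p(H^q(X),E)=0$ for $p<d$. In the
spectral sequence
\[
\Tor^R_p(H^q(X),E)\Rightarrow H^{q-p}(X\otimes_RG)
\]
the nonzero terms therefore satisfy $q\le d\le p$. Hence
$H^i(X\otimes_RG)=0$ for $i>0$.
\end{proof}

\section{A criterion for a ring to be a product of prime rings}
\label{sec4}

In this section $R$ is any noetherian ring of finite global dimension
which has an injective cogenerator $E$ with property (B). We keep the
notation $G\to E$. We use (B) in the following form.

\begin{lemma}
\label{baer}
Let $U$ be an ideal, let $L$ be a left ideal, and let
$f:L\to U\otimes_RG$ be a morphism in $D(R)$. If $LU=0$, then the induced
map $H^0(f):L\to U\otimes_RE$ is zero.
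\end{lemma}

\begin{proof}
Since $\Hom_{D(R)}(R/L,(U\otimes_RG)[1])=0$, the morphism $f$ extends to
$R$. So there is an element $y\in U\otimes_RE$ with $H^0(f)(x)=xy$ for
all $x\in L$. But $L$ kills $U\otimes_RE$.
\end{proof}

\begin{corollary}
\label{semiprime}
The ring $R$ is semiprime.
\end{corollary}

\begin{proof}
Let $U$ be an ideal with $U^2=0$. Let $e\in E$ and lift it to $g\in G_0$.
The map $u\mapsto u\otimes g$ is a morphism of complexes of left modules
$U\to U\otimes_RG$. By Lemma \ref{baer} we have $u\otimes e=0$ in
$U\otimes_RE$, and hence $ue=0$, for all $u\in U$. Since $E$ is faithful,
$U=0$.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}
\label{product}
The ring $R$ is a finite product of prime rings.
\end{proposition}

\begin{proof}
It is enough to show that each central idempotent $\varepsilon$ of $Q(R)$
lies in $R$, for then $R$ is a product of orders in simple artinian
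rings. Consider the ideals
\[
I=R\cap\varepsilon Q(R),\qquad I'=R\cap(1-\varepsilon)Q(R),\qquad
K=I\oplus I',
\]
and put $C=R/K$. Choose a regular element $c\in R$ with
$x=\varepsilon c\in R$, and put $x'=c-x$. Then $x\in I$ and $x'\in I'$.
The left annihilators of $x'$ and $x$ in $R$ are $I$ and $I'$
respectively.

We claim that $\Tor^R_1(C,E)=0$. The exact sequence of complexes
\[
0\to K\otimes_RG\to G\to C\otimes_RG\to0
\]
gives a morphism
\[
\delta:(C\otimes_RG)[-1]\to K\otimes_RG
=(I\otimes_RG)\oplus(I'\otimes_RG)
\]
in $D(R)$. The map $H^0(\delta)$ is an embedding of $\Tor^R_1(C,E)$ into
$(I\otimes_RE)\oplus(I'\otimes_RE)$. Let $z\in C\otimes_RG_1$ be a cycle,
and let $(y,y')$ be the image of its class. Since $Kz=0$, the assignment
$1\mapsto z$ defines a morphism of complexes $C\to(C\otimes_RG)[-1]$.
Form the composite
\[
Rx'\cong R/I\to C\to(C\otimes_RG)[-1]\to I\otimes_RG,
\]
where the last morphism is the first component of $\delta$. On $H^0$ it
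sends $x'$ to $y$. As $Rx'I=0$, Lemma \ref{baer} gives $y=0$. In the same
way $y'=0$, and the claim follows.

Since $E$ is a cogenerator, \eqref{dual} now yields
$\Ext^1_{R^{\op}}(C,R)=0$. Hence the map of right modules $K\to R$ given
by $a\mapsto\varepsilon a$ is left multiplication by some $r\in R$. In
particular $rc=\varepsilon c$, and so $\varepsilon=r\in R$.
\end{proof}

\section{Grothendieck groups and maximal orders}
\label{sec5}

We write $G_0(R)$ for the Grothendieck group of the category of finitely
generated modules. When $R$ is prime, the length of $Q(R)\otimes_RN$ over
$Q(R)$ defines a homomorphism $\rho:G_0(R)\to\Z$. The next lemma is due
in essence to Walker \cite{W}; see also \cite{BHM}.

\begin{lemma}
\label{rank}
Let $R$ be a prime local ring of finite global dimension. Then $\rho$ is
an isomorphism, and $R\cong M_n(D)$ for a noetherian local domain $D$.
\end{lemma}

\begin{proof}
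Choose a nonzero finitely generated projective module $P_0$ such that
$P_0/JP_0$ has minimal length. If $F$ is another nonzero finitely
generated projective, then there is a surjection $F/JF\to P_0/JP_0$. It
lifts to a split surjection $F\to P_0$. By induction $F$ is a direct sum
of copies of $P_0$.

Since the global dimension is finite, $[P_0]$ generates $G_0(R)$. The
intersection of $R$ with a minimal left ideal of $Q(R)$ has $\rho=1$.
Hence $\rho(P_0)=1$ and $\rho$ is an isomorphism. It follows that
$\End_R(P_0)$ embeds in the endomorphism ring of the simple module
$Q(R)\otimes_RP_0$. So $D=\End_R(P_0)^{\op}$ is a domain. Writing
$R\cong P_0^n$ we get $R\cong M_n(D)$, and then $D$ is noetherian and
local.
\end{proof}

\begin{proposition}
\label{order}
Let $R$ be a prime ring of finite global dimension which has an injective
cogenerator $E$ with property \textup{(B)}. If $\rho$ is injective, then
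$O_l(I)=R$ for every nonzero ideal $I$.
\end{proposition}

\begin{proof}
Suppose not, and choose $P$ as in Lemma \ref{conductor}. Put
$T=O_l(P)$, $S=R/P$ and $Q=Q(S)$. We shall prove that
\begin{equation}
\label{torvanish}
\Tor^R_n(Q,S)=0\qquad\text{for } n\ge1.
\end{equation}
This gives a contradiction. Indeed
\[
N\mapsto\sum_n(-1)^n\length_Q\Tor^R_n(Q,N)
\]
defines a homomorphism $G_0(R)\to\Z$, which by \eqref{torvanish} does not
vanish on $[S]$. On the other hand $\rho(S)=0$, so that $[S]=0$.

For $t\in T$ define an additive map $\mu_t:P\otimes_RE\to E$ by
$\mu_t(p\otimes e)=(tp)e$. Put $H=\ker\mu_1=\Tor^R_1(S,E)$. This is a
left $S$-module. We first observe that for $s\in S$
\begin{equation}
\label{detect}
\mu_t(sH)=0\text{ for all }t\in T\quad\Longrightarrow\quad s=0.
\end{equation}
To see this, identify $P^*=\Hom_{R^{\op}}(P,R)$ with
$\{q\in Q(R)\mid qP\subset R\}$, so that $R\subset T\subset P^*$. By
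\eqref{dual} we have $P\otimes_RE\cong\Hom_R(P^*,E)$. Under this
isomorphism $\mu_t$ is evaluation at $t$, and $H=\Hom_R(P^*/R,E)$. Since
$E$ is a cogenerator, $\mu_t(H)=0$ implies $t\in R$. If $r\in R$ lifts
$s$, then $\mu_t(sH)=\mu_{tr}(H)$. So the hypothesis of \eqref{detect}
gives $Tr\subset R$, and then $r\in P$ by Lemma \ref{conductor}.

Let $F\to S$ be a resolution by finitely generated projective
$R$-modules, and put $\bar F=S\otimes_RF$. Suppose that
\eqref{torvanish} fails for some $n\ge1$. Since $Q$ is flat over $S$,
there is a cycle $z\in\bar F_n$ whose image in $Q\otimes_S\bar F_n$ is
not a boundary. Since $Q$ is semisimple, there is a $Q$-linear map
$Q\otimes_S\bar F_n\to Q$ which vanishes on the boundaries but not on
$z$. Restrict it to $\bar F_n$ and multiply on the right by a common
denominator. We obtain an $S$-linear map $\varphi:\bar F_n\to S$ which
vanishes on the boundaries and has $s=\varphi(z)\ne0$.

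Let $y\in H$, and represent it by a cycle $\tilde y\in S\otimes_RG_1$.
The map $F_n\to S\otimes_RG_1$ given by
$v\mapsto\varphi(\bar v)\tilde y$, extended by zero in the other degrees,
is a morphism of complexes
\[
f:F\to(S\otimes_RG)[n-1].
\]
The target is killed by $P$. So any morphism from $F$ to it, and any
homotopy between two such morphisms, factors through $\bar F$. Hence the
homotopy class of $f$ determines a map $H_n(\bar F)\to H$. This map sends
$[z]$ to $sy$.

If $n\ge2$, then $f$ is null-homotopic by (B), and so $sy=0$.

If $n=1$, we use that $\Hom_{D(R)}(S,(P\otimes_RG)[1])=0$, again by (B).
It follows that $f$ is homotopic to a composite $F\to G\to S\otimes_RG$.
The first map lifts a homomorphism $S\to E$, say $1\mapsto e$, where
$Pe=0$. The induced map
\[
P\otimes_RS=\Tor^R_1(S,S)\to\Tor^R_1(S,E)\subset P\otimes_RE
\]
sends $p\otimes1$ to $p\otimes e$. Hence $sy=p\otimes e$ for some
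$p\in P$. For $t\in T$ we have $tp\in P$, and so $\mu_t(sy)=(tp)e=0$.

In both cases $\mu_t(sH)=0$ for all $t\in T$. Since $s\neq0$, this
contradicts \eqref{detect}. So \eqref{torvanish} holds.
\end{proof}

\section{Local and semilocal rings of finite global dimension}
\label{sec6}

We now put the preceding results together, starting with the semilocal
case.

\begin{theorem}
\label{semilocal}
Let $R$ be a noetherian semilocal ring of finite global dimension whose
radical has the left Artin--Rees property. If $R$ satisfies \textup{(G)},
then $R$ is a finite product of prime rings.
\end{theorem}

\begin{proof}
This follows from Propositions \ref{key} and \ref{product}.
\end{proof}

Our main result is the following.

\begin{theorem}
\label{main}
Let $R$ be a noetherian local ring of finite global dimension, with
radical $J$. Assume that the first nonzero module $\Ext^i_R(R/J,R)$ has
finite length.
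\begin{itemize}
\item[(a)] If $J$ has the left or the right Artin--Rees property, then
$R$ is a matrix ring over a noetherian local domain. In particular $R$ is
a domain if $R/J$ is a division ring.
\item[(b)] If $J$ has both Artin--Rees properties, then $R$ is a maximal
order.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{gorenstein} both $R$ and $R^{\op}$ satisfy (G).

(a) Theorem \ref{semilocal} applies to $R$ or to $R^{\op}$. A local ring
has no central idempotents other than $0$ and $1$, so $R$ is prime. By
Lemma \ref{rank} we have $R\cong M_n(D)$ with $D$ a noetherian local
domain. If $R/J$ is a division ring, then $n=1$.

(b) By Proposition \ref{key} and Lemma \ref{rank}, we may apply
Proposition \ref{order} to $R$ and to $R^{\op}$. Hence $O_l(I)=R=O_r(I)$
for every nonzero ideal $I$.
\end{proof}

In view of Lemma \ref{complete} we obtain the following.

\begin{corollary}
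\label{maincomplete}
Let $R$ be a complete noetherian local ring of finite global dimension
which satisfies \textup{(F)}. Then $R$ is a matrix ring over a domain,
and is a maximal order.
\end{corollary}

\section{Examples and comments}
\label{sec7}

Condition (F) holds for Auslander regular local rings. It also holds
whenever $\Ext^i_R(R/J,R)$ is $R/J$ for one value of $i$ and zero for the
others, which is the form that Poincar\'e duality usually takes. For
example, let $\Gamma$ be a pro-$p$ Poincar\'e duality group whose
completed group algebra $\mathbb{F}_p[[\Gamma]]$ is noetherian. Then this
algebra is a domain and a maximal order by Corollary \ref{maincomplete}.
No analytic structure on $\Gamma$ is needed for this.

The vanishing part of (G) cannot be omitted from Theorem
\ref{semilocal}. The ring of upper triangular $2\times2$ matrices over a
field satisfies all the other hypotheses and is not semiprime. This also
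shows that Proposition \ref{gorenstein} is special to local rings. The
same is true of Theorem \ref{main}(b), since a hereditary order over a
complete discrete valuation ring satisfies the hypotheses of Theorem
\ref{semilocal} and need not be maximal.

It is known that the original problem has a negative answer for rings
which are noetherian on one side only; see \cite{BHM}. Here is an
example. Let $K=\mathbb{Q}(t_1,t_2,\ldots)$ and $V=K[x]_{(x)}$. Define
$\sigma:K(x)\to K$ by $\sigma(x)=t_1$ and $\sigma(t_i)=t_{i+1}$. Let
$M=K$, with $V$ acting on the left through $\sigma$ and on the right
through its residue field. Let $A=V\oplus M$ with $M^2=0$. The nonzero
right ideals of $A$ are the free modules $x^nA$ and $M\cong A/xA$. So $A$
is local and right noetherian of right global dimension two, but it is
not semiprime. Lemma \ref{bimodule} is the place where we use both chain
conditions on the same bimodule.

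Finally, we do not expect (F) to be automatic. Rogalski and Sierra
\cite{RS} have constructed noetherian connected graded algebras of global
dimension four for which its graded counterpart fails. Their algebras are
domains. By Corollary \ref{maincomplete}, a complete noetherian local
ring of finite global dimension which is not prime would have to violate
(F) as well.

\end{document}
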